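\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{MainTh}{Main Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ug}{\underline{\mathfrak{g}}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sQ}{\mathsf{Q}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[BGG-type resolutions for Yangians and quantum loop algebras]
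{BGG-type resolutions and transfer matrices for all finite-dimensional irreducible modules
over Yangians and quantum loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct BGG-type resolutions of all finite-dimensional irreducible modules over the Yangian and the quantum
loop algebra of an arbitrary simple Lie algebra $\fg$. Their terms admit an analytic continuation in the highest
weight, and the corresponding transfer matrices factorise through Baxter $Q$-operators. This extends results of
Frassek, Karpov and Tsymbaliuk, which concern Kirillov--Reshetikhin modules over classical Yangians that remain
irreducible over $\fg$. The construction rests on an exact complex of modules over a quiver Hecke algebra, which
categorifies the antipode identity of the shuffle algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

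For every complex simple Lie algebra $\fg$ we obtain:
\begin{itemize}
\item A BGG-type resolution of every finite-dimensional irreducible module over the Yangian $Y(\fg)$. Its terms are
$Y(\fg)$-modules which can be analytically continued in the highest weight.
\item An alternating formula for the corresponding transfer matrix, together with a factorisation of each summand
through Baxter $Q$-operators.
\item A second resolution, whose terms deform in all parameters of the highest weight at once. Their transfer
matrices are sums of products of $Q$-operators alone.
\item The trigonometric counterparts of these results.
\end{itemize}

\subsection{Overview of earlier work}

In type $A$, the BGG resolution~\cite{BGG} can be pulled back along the evaluation homomorphism. This leads to the
determinant formula for the transfer matrices of evaluation modules~\cite{BFLMS,DM}. In other types there is no
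evaluation homomorphism. Frassek, Karpov and Tsymbaliuk~\cite{FKT} used instead a Cousin complex on $G/P$. It
resolves the $\fg$-module $L_{k\omega_i}$ by highest weight modules that are labelled by $W/W_{\mathfrak l}$, are
defined for all $k\in\BC$, and are generically irreducible. For classical $\fg$ and minuscule $\omega_i^\vee$, they
expressed the transfer matrix of $L_{k\omega_i}$ as an alternating sum of products of two $Q$-operators. Related
bilinear formulas appear in~\cite{FFK,ESV}. Their method needs a Yangian module that stays irreducible over $\fg$.
Exceptional types, more general highest weights and the trigonometric case are among the problems raised
in~\cite[\S10]{FKT}.

We use the relation between shifted Yangians and Webster's tensor product algebras~\cite{W1}. It was discovered
in~\cite{KTWWY} for simply-laced $\fg$. Varagnolo and Vasserot~\cite{VV} established it for shifted quantum affine
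algebras of all types, through an unfolding of the Dynkin diagram that already appears in~\cite{NW}. For simply-laced
$\fg$, this relation was recently used to describe the Grothendieck ring of category $\CO$ and to prove the extended
$QQ$-relations~\cite{KLLPW}. The closest predecessor of our complex is Webster's resolution, by standard modules, of
the simple module that categorifies the invariant vector of $V\otimes V^*$, see~\cite[Chapter~7]{W1}. In the language
used below, that is the case of two red letters.

\subsection{Shifted Yangians}

Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\fg$, with $d_ic_{ij}=(\alpha_i,\alpha_j)$ and $\min d_i=1$. Put
$d=\max d_i$ and $\kappa=dh^\vee/2$, where $h^\vee$ is the dual Coxeter number. Define $i^*$ by
$\alpha_{i^*}=-w_0\alpha_i$. The set $\BN$ contains $0$.

The shifted Yangian $Y_\mu$, $\mu\in\BZ^I$, has Drinfeld generating series $E_i(u)$, $F_i(u)$ and
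$H_i(u)=u^{\mu_i}+\cdots$, and $Y_0=Y(\fg)$; see~\cite{BFN,HZ}. An \emph{$\ell$-weight} is an $I$-tuple of ratios of
monic polynomials. Let $\Psi_{i,a}$ have $i$-th component $u+a$ and all other components $1$. We give it the weight
$a\omega_i/d_i$ and extend this to products. The category $\CO$ consists of the modules that are sums of
finite-dimensional generalized weight spaces, with weights bounded above. The $q$-character $\chi(V)$ is the formal sum
of the generalized eigenvalues of $(H_i(u))_{i\in I}$ on $V$. The irreducible module of highest $\ell$-weight $\psi$ is
denoted $L(\psi)$. By~\cite{D2}, the finite-dimensional irreducible $Y(\fg)$-modules are the $L(\psi)$ with
\begin{equation}\label{eq:dominant}
  \psi\ \text{a product of factors of the form}\ \Psi_{j,b+d_j}/\Psi_{j,b}\,.
\end{equation}
A \emph{polynomial family} $M(t)$, $t\in\BC$, is the family of fibres of a $Y_\mu[t]$-module that is graded by the root
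lattice, with graded pieces free of finite rank over $\BC[t]$.

\subsection{New BGG-type resolutions}

Let $\ug=\fg$ if $\fg$ is simply-laced. For $\fg$ of type $B_r$, $C_r$, $F_4$, $G_2$, let $\ug$ have type $A_{2r-1}$,
$D_{r+1}$, $E_6$, $D_4$, respectively. Each $i\in I$ is an orbit of a diagram automorphism of $\ug$. Choose a vertex
$\iota$ in this orbit, and let $\lambda_\iota$ be the corresponding fundamental weight of $\ug$. Let $\Pi_i$ be the set
of weights of the irreducible $\ug$-module $V(\lambda_\iota)$. For $\gamma\in\Pi_i$, let $l(\gamma)$ be the height of
$\lambda_\iota-\gamma$. We call $\gamma$ \emph{extremal} if it is a Weyl group translate of $\lambda_\iota$, and we
write $\gamma_-$ for the lowest weight.

A pair $(i,a)\in I\times\BC$ is \emph{admissible} for $\psi$ if $\re a\geq\re b$ for every $\Psi_{j,b}$ occurring in
$\psi$. If $\psi\neq1$ satisfies~\eqref{eq:dominant}, the natural choice is a factor $\Psi_{i,a}$ of the numerator with
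$\re a$ maximal. We put
\[
  \psi_t=\psi\cdot\Psi_{i,a+t}/\Psi_{i,a}\,,\qquad t\in\BC\,.
\]

\begin{MainTh}\label{mt1}
Let $L(\psi)$ be any finite-dimensional irreducible $Y(\fg)$-module, and let $(i,a)$ be admissible. There are polynomial
families $M_\gamma(t)$, $\gamma\in\Pi_i$, of nonzero $Y(\fg)$-modules in $\CO$ with the following properties.

\noindent\textup{(a)} For every $t\in d\BN$, in particular for $t=0$, there is an exact sequence of $Y(\fg)$-modules
\begin{equation}\label{eq:resolution}
  0\to M_{\gamma_-}(t)\to\cdots\to\bigoplus_{l(\gamma)=2}M_\gamma(t)\to\bigoplus_{l(\gamma)=1}M_\gamma(t)
  \to M_{\lambda_\iota}(t)\to L(\psi_t)\to0\,.
\end{equation}
\textup{(b)} If $\gamma$ is extremal, then $M_\gamma(t)$ is a highest weight module for $t\in d\BN$, and it is
irreducible for $t$ outside finitely many cosets of $\frac12\BZ$.
\end{MainTh}

If $\lambda_\iota$ is minuscule, then (b) applies to every term. For instance, every finite-dimensional irreducible
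$Y(\mathfrak{sl}_n)$-module is resolved by $\binom ni$ highest weight modules. The transfer matrices of~\cite{FKT}
correspond to $\psi=1$ and minuscule $\omega_i^\vee$. In that case $\lambda_\iota$ is minuscule and
$|\Pi_i|=|W/W_{\mathfrak l}|$. This number is $2r$ for $B_r$, $2^r$ for $C_r$, $27$ for $E_6$ and $56$ for $E_7$.

\subsection{BGG-relations and factorisations}

Let $\mathcal R(z)$ be Drinfeld's universal $R$-matrix~\cite{D1}. The universal transfer matrix of a $Y(\fg)$-module
$V\in\CO$ is
\[
  T_V(z)=\sum_{\varpi}\xi^{\varpi}\,(\mathrm{id}\otimes\mathrm{tr}_{V_\varpi})\,\mathcal R(z)\,,
\]
where $V_\varpi$ are the generalized weight spaces and $\xi$ is a formal twist. It specializes to the transfer matrix of
any spin chain. We fix the sign of $z$ so that the shift $u\mapsto u+b$ of $V$ corresponds to $z\mapsto z+b$. In
Subsection~\ref{ssec:Baxter} we extend $T_V(z)$ to modules over shifted Yangians.

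For $\gamma\in\Pi_i$ we define in Subsection~\ref{ssec:Q} a set $\CB_i(\gamma)$ of cardinality
$\dim V(\lambda_\iota)_\gamma$. Each $B\in\CB_i=\bigsqcup_\gamma\CB_i(\gamma)$ gives irreducible modules $\sQ_B(a)$,
$a\in\BC$, over a shifted Yangian. Their transfer matrices are the $Q$-operators $Q_B(z+a)$. The highest and the lowest
$\gamma$ give the positive and the negative prefundamental modules.

\begin{MainTh}\label{mt2}
In the setting of Main Theorem~\ref{mt1}, there are modules $N_B\in\CO$ over shifted Yangians, independent of $t$, such
that
\begin{align}
  T_{L(\psi_t)}(z)&=\sum_{\gamma\in\Pi_i}(-1)^{l(\gamma)}\,T_{M_\gamma(t)}(z)&&(t\in d\BN),\label{eq:BGG}\\
  T_{M_\gamma(t)}(z)&=\sum_{B\in\CB_i(\gamma)}T_{N_B}(z)\,Q_B(z+a+t)&&(t\in\BC).\label{eq:fact}
\end{align}
For extremal $\gamma$, the sum~\eqref{eq:fact} has one term and $N_B$ is irreducible. The same identities hold for
$q$-characters.
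\end{MainTh}

For $\psi=1$ the $N_B$ are themselves sums of modules $\sQ_{B'}(a-\kappa)$, $B'\in\CB_{i^*}$, so
that~\eqref{eq:fact} is bilinear in $Q$-operators, as in~\cite{FKT}. For general $\psi$, a complete factorisation is
obtained from a larger resolution. Write $\psi$ as a product of $m$ factors $\Psi_{j,b}^{\pm1}$, and attach to the
$k$-th factor the pair
\begin{equation}\label{eq:pairs}
  (i_k,a_k)=(j,b)\ \text{ for }\ \Psi_{j,b}\,,\qquad (i_k,a_k)=(j^*,b-\kappa)\ \text{ for }\ \Psi_{j,b}^{-1}\,.
\end{equation}

\begin{MainTh}\label{mt3}
Every $L(\psi)$, finite-dimensional or not, has a finite resolution in $\CO$ each of whose terms $G$ has the following
properties.

\noindent\textup{(a)} $G$ has a finite filtration whose quotients have transfer matrices of the form
$Q_{B_1}(z+a_1)\cdots Q_{B_m}(z+a_m)$ with $B_k\in\CB_{i_k}$.

\noindent\textup{(b)} $G$ has a flat deformation over $\BC[[s_1,\dots,s_m]]$, and the $q$-character of the generic fibre
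is a finite sum of products $\prod_k\chi(\sQ_{B_k}(a_k+s_k))$.
\end{MainTh}

\begin{MainTh}\label{mt4}
Let $q\in\BC^\times$ not be a root of unity. With the conventions of Section~\ref{sec:trig}, Main
Theorems~\ref{mt1}--\ref{mt3} hold for the quantum loop algebra $U_q(L\fg)$.
\end{MainTh}

\subsection{Outline of the paper}

In Section~\ref{sec:antipode} we construct the antipode complex. In Section~\ref{sec:functor} we pass from quiver Hecke
algebras to shifted Yangians, and describe $\ell$-weights by configurations of particles. In a finite-dimensional module
all particles stay to the left of a wall. The term of~\eqref{eq:resolution} of degree $k$ arises by sending $k$ particles
through the wall in the reverse order; this is done in Section~\ref{sec:resolution}. Section~\ref{sec:transfer} treats
transfer matrices and Section~\ref{sec:trig} the trigonometric case. Section~\ref{sec:further} lists what remains open.

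\section{The antipode complex}\label{sec:antipode}

In this section we attach an exact complex to an arbitrary module over a quiver Hecke algebra.

\subsection{Quiver Hecke algebras}

Consider a quiver without loops and with at most one arrow between any two vertices. Its vertices are called
\emph{letters}, and $(\cdot,\cdot)$ denotes its symmetric Cartan form. Let $\beta$ be a sum of $n$ letters. The algebra
$R(\beta)$ of~\cite{KL,R} is the algebra of operators on $\bigoplus_{\bj}\BC[y_1,\dots,y_n]e(\bj)$, where
$\bj=j_1\cdots j_n$ runs over the words of content $\beta$, generated by the projections $e(\bj)$, the \emph{dots} $y_k$,
and the operators
\begin{equation}\label{eq:pol}
  \tau_kf=\begin{cases}(y_k-y_{k+1})^{-1}(\mathsf s_kf-f)&\text{if }j_k=j_{k+1},\\
  (y_k-y_{k+1})\,\mathsf s_kf&\text{if }j_k\to j_{k+1},\\ \mathsf s_kf&\text{otherwise,}\end{cases}
  \qquad f\in\BC[y]e(\bj).
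\end{equation}
Here the transposition $\mathsf s_k$ acts on both variables and words. We put $R_n=\bigoplus_{|\beta|=n}R(\beta)$.

For any choice of reduced expressions, the elements $\tau_we(\bj)$ form a basis of $R(\beta)$ over $\BC[y]$. A change of
the reduced expression alters $\tau_w$ by shorter terms. In particular, the representation~\eqref{eq:pol} stays faithful
after completing $\BC[y]$. The defining relations show that $R(\beta)$ has the automorphisms $y_k\mapsto y_k+s$ (all $k$
at once) and
\[
  \sigma\colon\quad e(j_1\cdots j_n)\mapsto e(j_n\cdots j_1),\quad y_k\mapsto y_{n+1-k},\quad\tau_k\mapsto-\tau_{n-k}\,.
\]
On a block of $l$ equal letters, $\mathsf s_k=1+(y_k-y_{k+1})\tau_k$ defines an action of $S_l$. The dots and the
$\tau_k$ of the block generate an algebra of $l!\times l!$ matrices over the symmetric polynomials.

Unless stated otherwise, modules over $R(\beta)$ are finite-dimensional and the dots act nilpotently. We call $\bj$ a
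\emph{word of} $M$ if $e(\bj)M\neq0$. For an $R_a\otimes R_b$-module $Z$, the induced $R_{a+b}$-module is
$\Ind Z=\bigoplus_w\tau_w\otimes Z$, where $w$ runs over the $(a,b)$-shuffles. We write $A\circ B=\Ind(A\boxtimes B)$.

For a simple $R(\beta)$-module $A$, let $\varepsilon_j(A)$ (resp.\ $\varepsilon_j^*(A)$) be the largest $l$ such that a
word of $A$ ends (resp.\ begins) with $j^l$. Let $\mathsf E_j^{(l)}A$ be the space of $S_l$-invariants in the part of $A$
with words ending in $j^l$. We will use two known facts, see~\cite[\S3.2]{KL} and~\cite[\S6]{LV}:
\begin{equation}\label{eq:crystal}
  \mathsf E_j^{(l)}A\ \text{is a simple $R(\beta-lj)$-module for }l=\varepsilon_j(A),\qquad
  \varepsilon_j(A)+\varepsilon_j^*(A)\geq(\beta,j)\,.
\end{equation}

\subsection{Construction of the complex}

Let $\pi\colon\Ind Z\to Z$ take the coefficient of the longest shuffle. It is $R_b\otimes R_a$-linear, once the two
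factors acting on $Z$ are interchanged. Composition with $\pi$ gives a bijection
\begin{equation}\label{eq:coind}
  \Hom_{R_{a+b}}(M,\Ind Z)\simeq\Hom_{R_b\otimes R_a}(M,Z)\,,
\end{equation}
cf.~\cite[Theorem~2.2]{LV}. Indeed, the map $v\mapsto(r\mapsto\pi(rv))$ from $\Ind Z$ to the coinduced module is
unitriangular with respect to the length of shuffles.

Let $M$ be an $R_n$-module. Given a composition of $n$, with bars over some of its parts, restrict $M$ to the
corresponding tensor product of algebras, twist the barred factors by $\sigma$, and induce back to $R_n$. We denote the
result by $M[a_1,\overline{a_2},\dots]$; a bar over $1$ has no effect. There are homomorphisms
\[
  \mathsf m\colon M[\dots,a,b,\dots]\to M[\dots,a+b,\dots]\,,\qquad
  \eta\colon M[\dots,\overline{a+b},\dots]\to M[\dots,\overline a,\overline b,\dots]\,.
\]
The first is induced by the action map. The second is induced by the map that corresponds to the identity
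under~\eqref{eq:coind}, so it is characterized by $\pi\eta=\mathrm{id}$. By naturality, such maps commute when they
involve disjoint parts. The map $\mathsf m$ is associative. The map $\eta$ is coassociative: by~\eqref{eq:coind}, a map
into a module induced from three parts is determined by the coefficient of the longest shuffle, and for both composites
this coefficient is the identity.

Put $C_k=M[n-k,\overline k]$ for $0\leq k\leq n$, and define $\partial_k$ as the composite
\[
  C_k\xrightarrow{\ \eta\ }M[n-k,1,\overline{k-1}]\xrightarrow{\ \mathsf m\ }C_{k-1}\,.
\]
We have $C_k=\bigoplus_{|\delta|=k}C_\delta$, where $\delta$ is the content of the barred part, and $\partial$ maps
$C_\delta$ to $\bigoplus_jC_{\delta-j}$. For a set $K$ of letters, let $C^K(M)$ be the sum of the $C_\delta$ with $\delta$
supported on $K$.

\begin{Thm}\label{thm:antipode}
We have $\partial^2=0$. If the last letter of $\bj$ belongs to $K$, then the complex $e(\bj)C^K(M)$ is exact.
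\end{Thm}

\begin{proof}
For $n=2$, the map $\eta\colon M[\overline2]\to M[1,1]$ is $v\mapsto\tau_1\otimes v-1\otimes\tau_1v$. Indeed, this
formula satisfies $\pi\eta=\mathrm{id}$. It is a homomorphism because $\tau_1^2$ is a polynomial in the dots on each
word, and $\tau_1y_2-y_1\tau_1=y_2\tau_1-\tau_1y_1=\sum_je(jj)$. Hence $\mathsf m\eta\colon M[\overline2]\to M[2]$ is zero.
In general, associativity and coassociativity show that $\partial_{k-1}\partial_k$ factors through
\[
  M[n-k,\overline2,\overline{k-2}]\xrightarrow{\ \eta\ }M[n-k,1,1,\overline{k-2}]
  \xrightarrow{\ \mathsf m\ }M[n-k,2,\overline{k-2}]\,,
\]
which vanishes by the case $n=2$.

Write $C_k=C_k'\oplus C_k''$ as a vector space. Here $C_k'$ is the sum of the $\tau_w\otimes M$ for which the shuffle $w$
takes its last letter from the barred part, and $C_k''$ is the sum of the others. Put $c=\mathsf s_{n-1}\cdots\mathsf
s_{n-k+1}$. Since $\pi\eta=\mathrm{id}$, the element $\partial_k(1\otimes v)$ equals $\tau_c\otimes v$ plus terms
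$\tau_{c'}\otimes v'$ with $c'\in S_{n-1}$ shorter than $c$. These terms lie in $C'_{k-1}$, which is stable under
$R_{n-1}$. The shuffles $w$ occurring in $C_k'$ lie in $S_{n-1}$. The map $w\mapsto wc$ is a bijection from them to the
shuffles occurring in $C''_{k-1}$, and lengths add. So the component $C_k'\to C''_{k-1}$ of $\partial_k$ is the bijection
$\tau_w\otimes v\mapsto\tau_w\tau_c\otimes v$.

This bijection maps $e(\bj)C'_\delta$ onto $e(\bj)C''_{\delta-j_n}$. As $j_n\in K$, it restricts to a bijection in the
complex $D=e(\bj)C^K(M)$. On $D$ we get
$\operatorname{rank}\partial_k+\operatorname{rank}\partial_{k+1}\geq\dim D_k'+\dim D_k''=\dim D_k$, which forces
exactness.
\end{proof}

\begin{Rem}
The Euler characteristic of the complex is the antipode identity
$\sum_k(-1)^k(j_1\cdots j_{n-k})*(j_n\cdots j_{n-k+1})=0$ for the shuffle product $*$. The complex is a relative of
Kato's duality complex for Hecke algebras~\cite{Ka}.
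\end{Rem}

\section{From quiver Hecke algebras to shifted Yangians}\label{sec:functor}

In this section we construct an exact functor to modules over shifted Yangians. It is one direction of the equivalences
of~\cite{KTWWY,VV}. We include proofs, since we need the functor in all types and in families.

\subsection{Configurations}

A \emph{site} is a pair $(i,x)\in I\times\BC$, of type $i$ and position $x$. Its \emph{colour} is $(i,x+d_i\BZ)$. Join
the colours of $(i,x)$ and $(j,x')$ by an edge if
\[
  c_{ij}<0\qquad\text{and}\qquad x-x'\in\min(d_i,d_j)\cdot(\tfrac12+\BZ)\,.
\]
Orient these edges according to a fixed orientation of the Dynkin diagram of $\fg$. By inspection, every connected
component is the Dynkin diagram of $\ug$. We call the colours \emph{black letters}. We also take finitely many
\emph{red letters}. Each is labelled by a pair $(i,a)$, its type and position, and has one arrow, which points to the
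colour of $(i,a+d_i/2)$. Different red letters may carry the same label. In all contents $\beta$ below, each red letter
occurs at most once.

Order the sites and the red letters by the real parts of their positions, breaking ties arbitrarily. A
\emph{configuration} $c$ of content $\beta$ consists of the red letters of $\beta$ and a multiset of sites, called
\emph{particles}, whose colours are the black letters of $\beta$. Reading $c$ from left to right gives a word $\bj(c)$.
Let $S_c$ be the group permuting the particles within each site, and let $\epsilon_c\in e(\bj(c))R(\beta)e(\bj(c))$ be its
averaging idempotent. For a particle or red letter $p$, let $y_p$ be the dot in the place of $p$. The breaking of ties
is immaterial, since it only exchanges distinct letters that are not joined, and there $\tau_k=\mathsf s_k$.

The \emph{gap} $(i,b)$ has as its \emph{ends} the two sites $(i,b\pm d_i/2)$. A particle or red letter is \emph{inside}
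this gap if it lies between the ends and its letter is joined to their colour. A \emph{step} moves one particle from one
end of a gap to the other.

\subsection{The functor}

Fix $\beta$, and let $P_i$ index its black letters of type $i$, with multiplicity. Introduce variables $x_p$ for
$p\in P_i$ and $x_\rho$ for the red letters $\rho$. Let $D_p$ be the shift $x_p\mapsto x_p+d_i$, and put
$x_p^\pm=x_p\pm d_i/2$. Define
\[
  Z_{ij}(u)=\prod_{p\in P_j}\prod_{k=1}^{-c_{ji}}\Big(u+x_p+\big(k+\tfrac{c_{ji}-1}2\big)d_j\Big),\quad
  Z_i^+=\prod_{\rho\text{ of type }i}(u+x_\rho)\prod_{j\to i}Z_{ij}\,,\quad Z_i^-=\prod_{j\leftarrow i}Z_{ij}\,.
\]
The following is the homomorphism of~\cite{GKLO}, \cite[Appendix~B]{BFN}, \cite[\S5]{NW}, written in the variables
$x_p=-w_p-d_i/2$.

\begin{Thm}\label{thm:GKLO}
The formulas
\begin{gather*}
  H_i(u)\mapsto\frac{Z_i^+(u)Z_i^-(u)}{\prod_{p\in P_i}(u+x_p^+)(u+x_p^-)}\,,\\
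  E_i(u)\mapsto-\frac1{d_i}\sum_{p\in P_i}\frac{Z_i^+(-x_p^+)}{(u+x_p^+)\prod_{p'\neq p}(x_{p'}-x_p)}D_p\,,\qquad
  F_i(u)\mapsto\sum_{p\in P_i}\frac{Z_i^-(-x_p^-)}{(u+x_p^-)\prod_{p'\neq p}(x_{p'}-x_p)}D_p^{-1}\,,
\end{gather*}
where $p'\in P_i$, define a homomorphism from $Y_\mu$ to difference operators. Here $\mu_i$ is the degree of the image of
$H_i(u)$.
\end{Thm}

We expand these operators at a configuration $c$, substituting for each $x_p$ the position of $p$ plus $y_p$. By the
definition of the edges,
\begin{equation}\label{eq:H}
  H_i(u)=\prod_{b\in\BC}\frac{\prod_{p\text{ inside }(i,b)}(u+b+y_p)}{\prod_{p\text{ at an end of }(i,b)}(u+b+y_p)}\,.
\end{equation}
Setting $y=0$ gives an $\ell$-weight $\psi_c$. It determines $c$: for two different configurations of content $\beta$,
consider the gap to the right of the last site where they differ. A step of type $i$ to the right lowers the weight of
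$\psi_c$ by $\alpha_i$.

Let $\CC$ be the category of modules in which every word begins with a red letter and the red dots act by zero. It is
closed under subquotients and under $\circ$.

\begin{Prop}\label{prop:functor}
For an $R(\beta)$-module $M$, the space $\CF(M)=\bigoplus_c\epsilon_cM$ is naturally a $Y_\mu$-module. The summand
$\epsilon_cM$ has $\ell$-weight $\psi_c$, and $E_i(u)$, $F_i(u)$ make steps of type $i$ to the left and to the right,
respectively. The functor $\CF$ is exact and maps $\CC$ to $\CO$. For $A,B\in\CC$ with disjoint sets of red letters,
\begin{equation}\label{eq:mult}
  \chi(\CF(A\circ B))=\chi(\CF(A))\,\chi(\CF(B))\,.
\end{equation}
\end{Prop}

\begin{proof}
The operators of Theorem~\ref{thm:GKLO} commute with the permutations of each $P_i$. So they act on the direct sum, over
all $c$, of the fraction fields of $\BC[[y]]^{S_c}$. Suppose that $c'$ is obtained from $c$ by a step of a particle $p$
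across the gap $(i,b)$. In both words we place $p$ at the end of its block that faces the gap. Let $\theta$ be the
product of the $\tau_k$ that carry $p$ from its old place to its new one.

The factors of $Z_i^\pm$ that vanish at $c'$ are the $y_{p'}-y_p$ with $p'$ inside the gap, where $p'\to p$ for a step to
the left and $p\to p'$ for a step to the right. By~\eqref{eq:pol}, these are, up to sign, the factors produced by
$\theta$. Hence the component from $c$ to $c'$ of the coefficient of $u^{-k-1}$ in $E_i(u)$ or $F_i(u)$ is
\begin{equation}\label{eq:step}
  f\mapsto\Tr\big((-b-y_p)^k\,g\,\theta f\big)\,,\qquad
  \Tr(h)=\sum_{p'}(p\,p')\Big(\frac{h}{\prod_{p''\neq p}(y_{p''}-y_p)}\Big)\,.
\end{equation}
Here $p'$ and $p''$ run over the particles at the new site of $p$. The power series $g$ is invertible and is fixed by the
stabilizer of $p$ in $S_{c'}$. On the invariants of this stabilizer, $\Tr$ is up to sign a product of divided differences
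$\tau_l$.

Thus~\eqref{eq:H} and~\eqref{eq:step} are given by elements of $\epsilon_{c'}\widehat R\epsilon_c$, where $\widehat R$ is
the completion of $R(\beta)$ in the dots. By faithfulness, these elements satisfy the relations of $Y_\mu$. They
therefore act on $\CF(M)$, and $\CF$ is exact.

If $M\in\CC$, the particles of all $c$ with $\epsilon_cM\neq0$ lie to the right of the first red letter. This gives
$\CF(M)\in\CO$. Finally, $\dim\epsilon_cM=\dim e(\bj(c))M/|S_c|$, and a decomposition $c=c'+c''$ is realized by
$|S_c|/(|S_{c'}||S_{c''}|)$ shuffles. This proves~\eqref{eq:mult}.
\end{proof}

The next statement is a local form of Weekes' theorem on generators of Coulomb branches~\cite{Wee}.

\begin{Prop}\label{prop:sub}
Let $M\in\CC$. Every submodule $U$ of $\CF(M)$ equals $\CF(M')$, where $M'\subseteq M$ is generated by the spaces
$U_c=U\cap\epsilon_cM$. In particular, if $M$ is simple, then $\CF(M)$ is irreducible or zero.
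\end{Prop}

\begin{proof}
The $\psi_c$ are distinct, so $U=\bigoplus_cU_c$. Consider the coefficient of $(u+b)^{-k}$ in the partial fraction
expansion of $\log(H_i(u)/\psi_{c,i}(u))$. By~\eqref{eq:H}, it shows that $U_c$ is stable under
$\sum_{\text{inside}}y_p^k-\sum_{\text{ends}}y_p^k$ for every gap. By induction on the sites from right to left, $U_c$ is
stable under $\BC[y]^{S_c}$. Hence $\widetilde U_c=\BC[y]U_c$ satisfies $\epsilon_c\widetilde U_c=U_c$. It is stable under
the $\tau_k$ that cross two particles at the same site.

Let $\theta$ be a step from $c$ to $c'$. Let $v\in U_c$ and put $h=g\theta v$. By~\eqref{eq:step}, all $\Tr(y_p^kh)$ lie in
$U_{c'}$. Lagrange interpolation gives
\[
  h=\sum_kb_k\Tr(y_p^kh)\,,\qquad\text{where}\quad\sum_kb_kY^k=\prod_{p''\neq p}(y_{p''}-Y)\,.
\]
This holds in the polynomial representation, hence in $M$ by faithfulness. Therefore $\theta v\in\widetilde U_{c'}$. As
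$\theta$ crosses no equal letters, it permutes the dots, and so $\theta\widetilde U_c\subseteq\widetilde U_{c'}$.

It remains to show that $e(\bj(c'))R(\beta)\widetilde U_c\subseteq\widetilde U_{c'}$ for arbitrary $c$ and $c'$. By the
basis theorem, it suffices to find, for each $w$ with $w\bj(c)=\bj(c')$, a reduced expression made of steps and of
permutations within sites. The permutation $w$ assigns to each particle a destination site. We use induction on the total
number of steps needed to reach the destinations. If this number is zero, then $w\in S_c$.

Suppose that some particle has to move to the right, and let $p$ be the last such particle in $\bj(c)$. Move $p$ to the
right end of its block, and then make one step. None of the letters that $p$ passes has to move to the right. So each
crossing just made is an inversion of $w$, and $w=w'w''$ with lengths adding, where $w''$ is this move. The induction
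hypothesis applies to $w'$. If particles have to move only to the left, argue symmetrically.
\end{proof}

\subsection{$Q$-modules}\label{ssec:Q}

Take a single red letter $\rho=(i,a)$, joined to the colour $\iota$. On an $R(\rho+\nu)$-module in $\CC$ the element
$\tau_1$ acts by zero. The relation for $\tau_1^2$ then identifies these modules with the modules over the cyclotomic
quotient of $R(\nu)$ for the weight $\lambda_\iota$. By the categorification theorem~\cite{KK,W1}:
\begin{enumerate}
\item[(C1)] the set $\CB_i(\gamma)$ of simple modules, where $\gamma=\lambda_\iota-\nu$, has
$\dim V(\lambda_\iota)_\gamma$ elements;
\item[(C2)] $\rho j_1\cdots j_n$ is a word of one of them if and only if $f_{j_n}\cdots f_{j_1}v_{\lambda_\iota}\neq0$ in
$V(\lambda_\iota)$.
\end{enumerate}
Translation of positions identifies these sets for different $a$. For $B\in\CB_i$ we put $\sQ_B(a)=\CF(B)$. Every word of
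$B$ is of the form $\bj(c)$, as one sees by placing the particles far apart. So $\sQ_B(a)$ is nonzero, hence irreducible.
For $\nu=0$ it is $L(\Psi_{i,a})$. For simply-laced $\fg$ and extremal $\gamma$, these are the chamber modules
of~\cite{KLLPW}.

\begin{Lem}\label{lem:negative}
There is $B\in\CB_i$ with $\sQ_B(a)\simeq L(\Psi_{i^*,a+\kappa}^{-1})$.
\end{Lem}

\begin{proof}
Let $C(v)$ be the quantum Cartan matrix: $C_{jj}=v^{d_j}+v^{-d_j}$ and $C_{jk}=[c_{jk}]_v$ for $j\neq k$. Write the entries
of its inverse as $\widetilde C_{ij}=\sum_{n\geq0}\tilde c_{ij}(n)v^n$. By~\cite[\S4]{FO},
\begin{equation}\label{eq:FO}
  \tilde c_{ij}(n)\geq0\quad(0\leq n\leq2\kappa),\qquad\tilde c_{ij}(n+2\kappa)=-\tilde c_{ij^*}(n)\quad(n\geq0).
\end{equation}
List in order the sites to the right of $\rho$ whose colours lie in the component of $\iota$, and let $j_1,j_2,\dots$ be
these colours. Put $\gamma_0=\lambda_\iota$, $n_k=(\gamma_{k-1},j_k)$ and $\gamma_k=\gamma_{k-1}-n_kj_k$. Assign $n_k$ to
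the $k$-th site, $1$ to $\rho$, and $0$ to all other sites. By this recursion, for every gap the numbers at its two ends
have the same sum as the numbers inside it. These equations say that the number at the site $(j,a+n/2)$ is
$\tilde c_{ij}(n)$.

By~\eqref{eq:FO}, the numbers with $n<2\kappa$ are the multiplicities of a configuration $c$. Its generating function in
type $j$ is $\widetilde C_{ij}+v^{2\kappa}\widetilde C_{i^*j}$. Multiplying by $C(v)$, we see that the particles
contribute $\Psi_{i,a}^{-1}\Psi_{i^*,a+\kappa}^{-1}$ to $\psi_c$. Thus $\psi_c=\Psi_{i^*,a+\kappa}^{-1}$.

The word $\bj(c)=\rho j_1^{n_1}j_2^{n_2}\cdots$ produces an extremal vector of $V(\lambda_\iota)$. By (C2), it is a word of
some $B\in\CB_i$. After a step to the left, the word begins either with a black letter or with
$\rho j_1^{n_1}\cdots j_k^{n_k+1}$, so it is not a word of $B$. Hence all $E_j(u)$ annihilate $\epsilon_cB$.
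\end{proof}

\begin{Prop}\label{prop:real}
Write an $\ell$-weight $\psi$ as a product of factors $\Psi_{j,b}^{\pm1}$, and take red letters with the
labels~\eqref{eq:pairs}. Then $L(\psi)\simeq\CF(S)$ for a simple module $S\in\CC$ with these red letters.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:negative} and~\eqref{eq:mult}, there is a module $\CF(B_1\circ\cdots\circ B_m)$ whose $q$-character is
$\psi$ plus terms of lower weight. Take the composition factor $S$ of $B_1\circ\cdots\circ B_m$ for which $\psi$ occurs in
$\CF(S)$, and apply Proposition~\ref{prop:sub}.
\end{proof}

\section{BGG-type resolutions}\label{sec:resolution}

In this section we construct polynomial families of induced modules and prove Main Theorem~\ref{mt1}.

\subsection{Analytic continuation}

Let $X$ be an $R(\beta')\otimes R(\beta'')$-module that belongs to $\CC$ with respect to each factor. Translating all
letters of $\beta''$ by $t\in\BC$ preserves the arrows between them, and turns $X$ into a module $X^t$.

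\begin{Prop}\label{prop:family}
There is a polynomial family whose fibre at $t$ is $\CF(\Ind X^t)$, where for $\re t<0$ the two factors are induced in
the opposite order. If $X$ is simple, the fibres are irreducible or zero for $t$ outside finitely many cosets of
$\frac12\BZ$.
\end{Prop}

\begin{proof}
First let $t$ be an indeterminate. Expand the operators of Theorem~\ref{thm:GKLO} at the pairs of configurations
$(c',c''+t)$. The factors that involve both groups of letters are invertible power series over $\BC(t)$. So the proof of
Proposition~\ref{prop:functor}, applied to $R(\beta')\otimes R(\beta'')$, gives a graded action on
\[
  \mathbb V=\bigoplus_{c',c''}(\epsilon_{c'}\otimes\epsilon_{c''})X\otimes\BC(t)\,.
\]

Now fix $t_0\in\BC$ and put $s=t-t_0$. Let $X_s$ be $X^{t_0}[[s]]$, with $s$ added to all dots of the second factor. Power
series in the dots converge $s$-adically on $\Ind X_s$, which we induce in the order specified for $t_0$. Hence
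$\mathbb L_{t_0}=\CF(\Ind X_s)$ is defined. Its graded pieces are free over $\BC[[s]]$, and its fibre at $s=0$ is
$\CF(\Ind X^{t_0})$.

After inverting $s$, the dots have eigenvalue $0$ on the first group and $s$ on the second. Complete the quiver Hecke
algebra over $\BC((s))$ at these eigenvalues. Wherever $y_k$ and $y_{k+1}$ have different eigenvalues, $y_k-y_{k+1}$ is
invertible, so $\mathsf s_k$ belongs to the completed algebra by~\eqref{eq:pol}. By the basis theorem, this algebra is a
matrix algebra over the completion of $R(\beta')\otimes R(\beta'')$, with matrix units given by the shuffle permutations.
These permutations give an isomorphism
\[
  \epsilon_c\Ind X_s[s^{-1}]\simeq\bigoplus_{c=c'+(c''+t_0)}(\epsilon_{c'}\otimes\epsilon_{c''})X((s))\,.
\]
Under it, the Yangian generators act by elements of the completion of $R(\beta')\otimes R(\beta'')$. In the faithful
polynomial representation, these elements are the expansions of the difference operators at $(c',c''+t_0+s)$. So they
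agree with the elements that define the action on $\mathbb V$. Thus $\mathbb L_{t_0}$ is an invariant lattice in
$\mathbb V\otimes_{\BC(t)}\BC((s))$.

Fix a degree; it involves finitely many pairs $(c',c'')$. We claim that in this degree $\mathbb L_{t_0}$ is the standard
lattice $\bigoplus(\epsilon_{c'}\otimes\epsilon_{c''})X[[s]]$ for all but finitely many $t_0$. Outside finitely many cosets
of $\frac12\BZ$, no letter of the first group is equal or joined to a letter of the second. Then $\tau_w=w$ for all
shuffles, and the lattice is standard. In this case $\Ind X^{t_0}$ is also simple when $X$ is, which proves the last
assertion of the proposition. If $|\re t_0|$ is large, one group lies entirely to the left of the other, in the order of
induction. Then the standard lattice lies in $1\otimes X_s$. It is a direct summand of $\mathbb L_{t_0}$ of full rank, so
the two coincide. This proves the claim.

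It follows that $\{v\in\mathbb V\mid v\in\mathbb L_{t_0}\text{ for all }t_0\}$ is a $Y_\mu[t]$-module whose graded pieces
are free of finite rank and whose completions are the $\mathbb L_{t_0}$.
\end{proof}

\subsection{Proof of Main Theorem~\ref{mt1}}\label{ssec:proof}

Write $\psi=(\psi\Psi_{i,a}^{-1})\cdot\Psi_{i,a}$, with the first factor in lowest terms, and apply
Proposition~\ref{prop:real}. We get $L(\psi)=\CF(S)$ for a simple $R(\beta)$-module $S\in\CC$. By admissibility, we may
break ties so that $\rho=(i,a)$ is the last red letter. Let $c_0$ be the configuration with $\psi_{c_0}=\psi$.

\smallskip
\emph{Step 1: every word of $S$ ends with a red letter.} Suppose that some word ends with a black letter $j$. By
Frobenius reciprocity, $S$ is a quotient of $S'\circ L_j$, where $L_j$ is the one-dimensional $R(j)$-module and
$S'\boxtimes L_j$ embeds in the restriction of $S$. Since $\bj(c_0)$ is a word of $S$, deleting a suitable particle from
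$c_0$ gives a configuration $c'$ such that $\bj(c')$ is a word of $S'$. Then $\bj(c')j$ is a word of $S$. It is the word of
infinitely many configurations, obtained by adding to $c'$ a particle far to the right. This contradicts
$\dim L(\psi)<\infty$.

In particular, all particles of $c_0$ precede $\rho$.

\smallskip
\emph{Step 2: the resolution.} Let $K$ consist of $\rho$ and all black letters. Every word $\bj(c)$ ends with a letter of
$K$. Hence $\CF(C^K(S))$ is exact by Theorem~\ref{thm:antipode}. We have $C_0=S$, and by Step~1 $C_\delta=0$ if
$\delta\neq0$ is purely black. The remaining summands are $C_{\rho+\nu}=\Ind X_\gamma$, where $\nu$ is black and
$\gamma=\lambda_\iota-\nu$. Here $X_\gamma$ is the restriction of $S$ to $R(\beta-\rho-\nu)\otimes R(\rho+\nu)$, with the
second factor twisted by $\sigma$.

By Step~1, $X_\gamma$ belongs to $\CC$ with respect to both factors. By (C1), it vanishes unless $\gamma\in\Pi_i$. We
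define $M_\gamma(t)$ to be the family attached to $X_\gamma$ in Proposition~\ref{prop:family}. This
gives~\eqref{eq:resolution} for $t=0$.

A translation by $t\in d\BN$ fixes all colours and moves $\rho$ to the right. So the same complex $C^K(S)$ gives an exact
sequence with terms $M_\gamma(t)$, ending with the module $\CF(S)$ formed for the new position of $\rho$. The words of
$c_0$, and of the configurations obtained from $c_0$ by a step to the left, are unchanged. Hence $\epsilon_{c_0}S$ is still
nonzero and annihilated by all $E_j(u)$, and its $\ell$-weight is now $\psi_t$. By Proposition~\ref{prop:sub}, the last
module is $L(\psi_t)$. This proves~(a).

\smallskip
\emph{Step 3: $X_\gamma$ is simple for extremal $\gamma$.} Let $j$ be a black letter. By~\eqref{eq:H}, the exponents in
$\psi_{c_0}$ of the gaps with ends of colour $j$ add up to $-(\beta,j)$. By~\eqref{eq:dominant} they add up to zero. Hence
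$(\beta,j)=0$.

Choose extremal weights $\lambda_\iota=\gamma_0,\dots,\gamma_l=\gamma$ such that $\gamma_k=\gamma_{k-1}-n_kj_k$ and
$n_k=(\gamma_{k-1},j_k)>0$. Put $A_0=\mathsf E_\rho^{(1)}S$ and $A_k=\mathsf E_{j_k}^{(n_k)}A_{k-1}$. The module $A_0$ is
simple by~\eqref{eq:crystal}. Suppose that $A_{k-1}$ is simple. Its content pairs with $j_k$ to $n_k$, and
$\varepsilon^*_{j_k}(A_{k-1})=0$. So~\eqref{eq:crystal} gives $\varepsilon_{j_k}(A_{k-1})\geq n_k$. A strict inequality
would make $\rho j_1^{n_1}\cdots j_k^{n_k+1}$ a word of the second factor of some $X_{\gamma'}$, contrary to (C2). Hence
equality holds, and $A_k$ is simple.

By (C1), $\CB_i(\gamma)$ has one element $B$, and by (C2) $\rho j_1^{n_1}\cdots j_l^{n_l}$ is a word of $B$. So the
averaging idempotent of this word kills no composition factor of $X_\gamma$. Its image in $X_\gamma$ is the simple module
$A=A_l$. Therefore $X_\gamma\simeq A\boxtimes B$.

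\smallskip
\emph{Step 4: proof of} (b). The module $S$ is a quotient of $A\circ\sigma^*B$. So $c_0$ contains a subconfiguration $c'$
such that $\bj(c')$ is a word of $A$. Thus $\CF(A)$ is nonzero, hence irreducible. Let $c_A$ and $c_B$ be the
configurations of the highest weight vectors $v_A\in\CF(A)$ and $v_B\in\CF(B)$. Since $c'$ is obtained from $c_A$ by steps
to the right, all of $c_A$ precedes $\rho$. Hence $\bj(c_A+c_B)=\bj(c_A)\bj(c_B)$, and $1\otimes v_A\otimes v_B$ lies in
$\epsilon_{c_A+c_B}(A\circ B)$. By~\eqref{eq:mult}, this vector spans the highest weight space of $M_\gamma(0)$. It
generates $A\circ B$, so it generates $M_\gamma(0)$ by Proposition~\ref{prop:sub}.

The same argument applies to every $t\in d\BN$. By~\eqref{eq:mult}, all fibres $M_\gamma(t)$ are nonzero, so their generic
irreducibility follows from Proposition~\ref{prop:family}.

\smallskip
\emph{Step 5: all terms are nonzero.} Let $\gamma\in\Pi_i$ be arbitrary, and write $X_{\gamma_-}=A\boxtimes B$. Some
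nonzero monomial of weight $\gamma$ in $V(\lambda_\iota)$ can be lowered to the lowest weight. So $B$ has a word
$\rho\bj'\bj''$ in which $\bj'$ has content $\lambda_\iota-\gamma$. By Step~4, $A$ has a word $\bj(c')$. Then $X_\gamma$ has
the pair of words $(\bj(c')\bj''_{\mathrm{rev}},\,\rho\bj')$, where $\bj''_{\mathrm{rev}}$ is $\bj''$ reversed. Both are
words of configurations. Hence $M_\gamma(t)\neq0$ by~\eqref{eq:mult}. \qed

\begin{Rem}
Let $\fg=\mathfrak{sl}_2$ and $\psi=(u+k)/u$. The red letters $\rho'$ and $\rho$ have positions $-1$ and $k$, and $S$ has
the single word $\rho'j\rho$. In $L(\psi)$ the particle occupies one of the $k+1$ sites between the red letters. In the two
terms of~\eqref{eq:resolution} it occupies any site to the right of $\rho'$, respectively of $\rho$. These terms are the two
Verma modules of the usual BGG resolution.
\end{Rem}

\section{Transfer matrices and factorisation}\label{sec:transfer}

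In this section we prove Main Theorems~\ref{mt2} and~\ref{mt3}.

\subsection{Baxter operators}\label{ssec:Baxter}

The following lemma is a formal version of the generalized Baxter relations of~\cite{FH}. Its proof uses asymptotic
modules, as in~\cite{HJ,Z}.

\begin{Lem}\label{lem:Q}
There are commuting formal series $Q_j(z)$, $j\in I$, such that for every $Y(\fg)$-module $V\in\CO$ the transfer matrix
$T_V(z)$ is obtained from $\chi(V)$ by the substitution $\Psi_{j,b}\mapsto Q_j(z+b)$.
\end{Lem}

\begin{proof}
Consider the ring of formal sums of $\ell$-weights of degree zero, with finitely many terms of each weight and with
weights bounded above. By triangularity, the $\chi(L(\psi))$ form a topological basis of this ring. Both $\chi(V)$ and
$T_V(z)$ are additive in exact sequences and multiplicative on tensor products~\cite{Kn,D1}. Hence $T_V=T(\chi(V))$ for a
continuous ring homomorphism $T$, which is compatible with shifts. In particular, all coefficients of all transfer matrices
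commute.

Apply Proposition~\ref{prop:family} to the pair of modules that give $L(\Psi_{j,0}^{-1})$ and $L(\Psi_{j,0})$. We get a
polynomial family $W(b)$ with $\chi(W(b))=\chi(W(0))\Psi_{j,b}/\Psi_{j,0}$, and $\chi(W(0))$ is invertible. So the
coefficients of
\[
  f(z,b)=\xi^{-b\omega_j/d_j}\,T(\Psi_{j,b}/\Psi_{j,0})=1+O(z^{-1})
\]
are polynomial in $b$. Moreover, $f(z,b+b')=f(z,b)f(z+b,b')$. Differentiating at $b'=0$ gives
$\partial_b\log f(z,b)=g(z+b)$ for a series $g(z)=\sum_{k\geq0}g_kz^{-k-1}$. Put
\[
  Q_j(z)=\xi^{z\omega_j/d_j}z^{g_0}\exp\Big(-\sum_{k\geq1}g_kz^{-k}/k\Big)\,,
\]
where the prefactor is a formal symbol with the obvious behaviour under shifts of $z$. Then
$T(\Psi_{j,b}/\Psi_{j,0})=Q_j(z+b)/Q_j(z)$, as required.
\end{proof}

For modules over shifted Yangians we define $T_V(z)$ by the same substitution. We write $Q_B(z)$ for the transfer matrix
of $\sQ_B(0)$, so that $\sQ_B(a)$ has transfer matrix $Q_B(z+a)$.

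\begin{proof}[Proof of Main Theorem~\ref{mt2}]
Formula~\eqref{eq:BGG} follows from~\eqref{eq:resolution}. For $B\in\CB_i(\gamma)$, let $N_B$ be the direct sum of the
$\CF(A)$ over the composition factors $A\boxtimes B$ of $X_\gamma$. By exactness and~\eqref{eq:mult},
\[
  \chi(M_\gamma(t))=\sum_{B\in\CB_i(\gamma)}\chi(N_B)\,\chi(\sQ_B(a+t))\,.
\]
Lemma~\ref{lem:Q} turns this into~\eqref{eq:fact}. The assertion about extremal $\gamma$ was proved in Steps~3 and~4 of
Subsection~\ref{ssec:proof}.
\end{proof}

\subsection{Complete factorisation}

Let $L(\psi)=\CF(S)$ as in Proposition~\ref{prop:real}, where $S$ has content $\beta$. Number the red letters
$\rho_1,\dots,\rho_m$ from left to right. Let $e$ be the sum of the $e(\bj)$ in which they appear in this order. The red
dots are central; denote them by $s_1,\dots,s_m$. Take the quotient of $eR(\beta)e$ by the ideal generated by the $e(\bj)$
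with $j_1$ black, and extend scalars to $\mathbb S=\BC[[s_1,\dots,s_m]]$. Call the result $\widetilde\BT$. Its reduction
$\BT$ at $s_1=\dots=s_m=0$ is Webster's tensor product algebra~\cite[Chapter~4]{W1}. All $\epsilon_c$ lie in $eR(\beta)e$.
Hence $\CF$ is defined and exact on $\BT$-modules, and $\CF(eS)=L(\psi)$.

For a module $X$ over the tensor product of the $m$ cyclotomic quotients, put $\Delta(X)=e\Ind X$. This is Webster's
standardization functor: both are formed by inducing, and killing the diagrams in which a black strand first crosses the red
strand of its own block to the left. For $\bB=B_1\boxtimes\cdots\boxtimes B_m$ with $B_k\in\CB_{i_k}$, let $P_\bB$ be its
projective cover. By~\cite[Chapter~5]{W1}, the algebra $\BT$ is finite-dimensional and standardly stratified in the sense
of~\cite[\S2]{LW}, with proper standard modules $\Delta(\bB)$. Together with the duality on $\BT$-modules
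and~\cite[Lemmas~2.4 and~2.5]{LW}, this gives:
\begin{enumerate}
\item[(S1)] The simple modules are the heads of the $\Delta(\bB)$. The other composition factors of $\Delta(\bB)$ lie in
strictly smaller strata.
\item[(S2)] The class of modules filtered by the $\Delta(\bB)$ contains the projectives and is closed under kernels of
surjections.
\item[(S3)] $\dim\BT=\sum_\bB\dim\Delta(\bB)\cdot\dim\Delta(P_\bB)$.
\end{enumerate}

Adding $s_k$ to the dots of the $k$-th factor deforms $\Delta(X)$ to a $\widetilde\BT$-module $\widetilde\Delta(X)$ that is
free over $\mathbb S$. Let $\mathbb K$ be the fraction field of $\mathbb S$. The idea of the next lemma is that
of~\cite{W2}.

\begin{Lem}\label{lem:flat}
The algebra $\widetilde\BT$ is free of finite rank over $\mathbb S$. The simple modules over $\widetilde\BT_{\mathbb K}$ are
the $\widetilde\Delta(\bB)_{\mathbb K}$.
\end{Lem}

\begin{proof}
By the graded Nakayama lemma, $\widetilde\BT$ is generated over $\mathbb S$ by $\dim\BT$ elements. Over $\mathbb K$, the
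dots of the $m$ groups have distinct eigenvalues. The matrix algebra argument of Proposition~\ref{prop:family} shows that
$\widetilde\Delta(X)_{\mathbb K}$ determines $X_{\mathbb K}$ and has the same submodules and endomorphisms. Thus the
$\widetilde\Delta(\bB)_{\mathbb K}$ are absolutely simple and pairwise non-isomorphic, and they are the heads of the
$\widetilde\Delta(P_\bB)_{\mathbb K}$. By (S3), their projective covers already contribute at least $\dim\BT$ to
$\dim\widetilde\BT_{\mathbb K}$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt3}]
Call a $\BT$-module \emph{good} if it is filtered by the $\Delta(\bB)$ and lifts to a $\widetilde\BT$-module that is free of
finite rank over $\mathbb S$. By~\eqref{eq:mult} and Lemmas~\ref{lem:Q} and~\ref{lem:flat}, the image of a good module under
$\CF$ has properties (a) and (b). So it suffices to show that every finite-dimensional $\BT$-module has a finite resolution
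by good modules.

If $G$ is good, then so are the free module $\BT\otimes_\BC G$ and the kernel $\Omega G$ of $\BT\otimes_\BC G\to G$, by
(S2) and Lemma~\ref{lem:flat}. Given a finite good resolution $G_\bullet$, the cone of
$\Omega G_\bullet\to\BT\otimes G_\bullet$ is another one. If $G_\bullet$ is projective in degrees less than $k$, then the
cone is projective in degrees at most $k$. So we can make a finite good resolution projective in any given finite range of
degrees.

Now let $0\to M'\to M\to M''\to0$ be exact, and let $G'_\bullet$ and $G''_\bullet$ be finite good resolutions of $M'$ and
$M''$. Let $l$ be the length of $G'_\bullet$, and make $G''_\bullet$ projective in degrees at most $l+1$. The horseshoe
construction uses projectivity only in these degrees, because the last map of the resolution $G'_\bullet$ is injective. It
gives a resolution of $M$ with terms $G'_k\oplus G''_k$. Thus the existence of a finite good resolution is preserved by
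extensions.

Finally, a simple module is the quotient of some $\Delta(\bB)$ by its radical. By (S1) and induction on the strata, the
radical has a finite good resolution. Appending the good module $\Delta(\bB)$ gives one for the simple module.
\end{proof}

\section{Trigonometric version}\label{sec:trig}

In this section we fix the conventions for Main Theorem~\ref{mt4} and prove it.

Fix $\log q$. Positions now lie in the group $\mathbb A=\BC/\frac{\pi\sqrt{-1}}{\log q}\BZ$, which $x\mapsto q^{2x}$
identifies with $\BC^\times$. Since $q$ is not a root of unity, $\frac12\BZ$ embeds in $\mathbb A$. We extend the inclusion
$\frac12\BZ\subset\mathbb R$ to a homomorphism $\re\colon\mathbb A\to\mathbb R$. Shifted Yangians are replaced by the shifted
quantum affine algebras of~\cite{FT}, and the $i$-th component of $\Psi_{i,a}$ becomes $q^a-q^{-a}u^{-1}$. We identify
$\ell$-weights that differ by signs of their components, and likewise modules that differ by the corresponding sign
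automorphisms. Polynomial families are taken over $\BC[q^{\pm t}]$. With these conventions, \eqref{eq:dominant} again
describes the finite-dimensional irreducible modules~\cite{CP}.

\begin{proof}[Proof of Main Theorem~\ref{mt4}]
The counterpart of Theorem~\ref{thm:GKLO} is~\cite[Theorem~7.1]{FT}. After the substitution $w_p=q^{-2x_p-d_i}$ and a
rescaling of the generators by central units, it takes the following form. In $H_i(u)$, each factor $u+x$ becomes
$q^x-q^{-x}u^{-1}$. In the $k$-th modes of $E_i$ and $F_i$, where $k\in\BZ$, the factor $(u+x_p^\pm)^{-1}$ becomes
$q^{-2kx_p^\pm}$, every other linear factor $x$ becomes $q^x-q^{-x}$, and each summand is multiplied by an invertible
monomial. For $\mu=0$, the values of $H_i(u)$ at $0$ and $\infty$ are mutually inverse, so we get representations of
$U_q(L\fg)$.

Square roots enter these formulas only through the $q^{x_\rho}$ and the products $\prod_{p\in P_j}q^{x_p}$. A choice of their
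signs at one configuration determines them at all configurations of the same content, by following steps.

Sections~\ref{sec:functor}--\ref{sec:transfer} use three properties of the difference operators, and all three persist.
First, the factors that vanish at a configuration are the same as before, up to invertible power series. Second, the
partial fraction expansion of $\log H_i(u)$ in Proposition~\ref{prop:sub} now gives the power sums of the $q^{-2y_p}-1$. These
generate the same operators as the power sums of the $y_p$. Third, in~\eqref{eq:step} the powers of $q^{-2y_p}$ span a dense
subspace of $\BC[[y_p]]$. Hence the constructions of the functor, the families and the two resolutions apply unchanged, and
so do the resulting identities of $q$-characters.

Lemma~\ref{lem:Q} is replaced by known results. The simple objects in the category $\CO$ of the quantum Borel algebra have
arbitrary rational highest $\ell$-weights~\cite{HJ}. By triangularity, all our $q$-characters therefore define classes in
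its completed Grothendieck ring. Transfer matrices give a ring homomorphism on that ring~\cite{FH}. It defines the $Q_B$ and
converts our identities of $q$-characters into identities of transfer matrices, the shifts of $z$ now being multiplicative.
\end{proof}

\section{Further generalizations}\label{sec:further}

\noindent\underline{\emph{Smaller complete resolutions}}

\noindent The resolution~\eqref{eq:resolution} is explicit, and its length depends only on $\fg$ and $i$, but it varies one
parameter. The resolution of Main Theorem~\ref{mt3} varies all parameters, but it is not minimal, and its terms are only
filtered by completely factorised modules. We do not know whether these filtrations can always be replaced by direct sums
when the factors may be induced in any order.

\medskip
\noindent\underline{\emph{Other algebras}}

\noindent We have not treated twisted quantum loop algebras, roots of unity, or the supersymmetric chains proposed
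in~\cite[\S10]{FKT}. Nor does our construction produce closed formulas for Lax matrices in the exceptional types.

\end{document}
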